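\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\begin{document}

\title[A uniform subconvex bound for $GL(3)$]{Quadratic twists, the large sieve and a uniform subconvex bound for $GL(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any cuspidal automorphic representation of $GL(3)$ over $\mathbb Q$, of analytic conductor $C$, and let $\chi$ be a primitive character to any modulus $q$. We show that
$$
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_\varepsilon C^{\frac14+\frac1{24}+\varepsilon}\bigl(q(2+|t|)\bigr)^{\frac34-\frac1{24}+\varepsilon}.
$$
This comes from an inequality of Burgess type, which gives cancellation in the twisted coefficient sums as soon as their length exceeds the product of the two conductors by a small power.
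\end{abstract}

\maketitle

\section{Introduction}

Consider a unitary cuspidal automorphic representation $\pi$ of $GL(3)$ over $\mathbb Q$. No condition is placed on its level $M$, its central character or its archimedean component. Write
$$
L(s,\pi)=\sum_{n\geq1}\lambda(n)n^{-s}
$$
for its $L$-function, $\prod_{i=1}^3\Gamma_{\mathbb R}(s+\mu_i)$ for the gamma factor, and $C=M\prod_i(1+|\mu_i|)$ for the analytic conductor. Let $\chi$ be a primitive Dirichlet character modulo $q\geq1$, let $t$ be real, and put
$$
T=q(2+|t|).
$$
The analytic conductor of $L(1/2+it,\pi\otimes\chi)$ is $O(CT^3)$, see \cite{BH}. It has exactly this order if, for instance, $(q,M)=1$ and the $\mu_i$ are bounded. Convexity therefore gives the bound $(CT^3)^{1/4+\varepsilon}$. We improve this by the factor $(C/T)^{1/24}$.

\begin{theorem}\label{thm1}
With an implied constant depending on $\varepsilon$ alone,
$$
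L\left(\tfrac12+it,\pi\otimes\chi\right)\ll C^{\frac7{24}+\varepsilon}\,T^{\frac{17}{24}+\varepsilon}.
$$
\end{theorem}

For a fixed form of level one that need not be self-dual, subconvexity was first proved by Munshi, in the $t$-aspect in \cite{Mu3} and, under the Ramanujan--Selberg conjecture, for prime $q$ in \cite{Mu4}. For prime $q$ an unconditional saving of $1/36$ in the exponent is due to Holowinsky and Nelson \cite{HN}, and one of $1/32$ to Sharma \cite{Sh}. Hybrid versions are in \cite{Lin} and \cite{HX}. Berta \cite{Be} and Schumacher \cite{Sc} obtain the saving $1/36$ for fixed forms over number fields. Nelson \cite{Ne} and Hu and Nelson \cite{HuN} treat $GL(n)$ when the conductor does not drop. To my knowledge $1/32$ is the best saving in print for a general form and prime $q$. Theorem~\ref{thm1} improves it, and it holds for every modulus. It also allows the form to vary, with arbitrary ramification, throughout the range $C\leq T^{1-\eta}$.

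The theorem falls short of subconvexity in the level aspect proper, since it gives nothing for $C\geq T$. Better exponents are also known for fixed forms in some special cases: in the $t$-aspect alone \cite{ALM}, for high prime powers \cite{SZ}, and for self-dual forms \cite{Bl}, \cite{GHLN}.

Let $V$ be a smooth function supported in $[1,2]$ with $V^{(j)}\ll_j1$, and set
$$
S(N)=\sum_{n\geq1}\lambda(n)\chi(n)n^{-it}V\left(\frac nN\right).
$$
Our main estimate concerns these sums.

\begin{theorem}\label{thm2}
For all $N\geq1$,
$$
S(N)\ll N^{\frac{11}{12}}(CT)^{\frac1{12}}(CTN)^\varepsilon .
$$
The implied constant depends only on $\varepsilon$ and on the bounds for the derivatives of $V$.
\end{theorem}

This is non-trivial for $N\geq(CT)^{1+\eta}$. For fixed $\pi$ that length is essentially the cube root of the conductor of the twist. For comparison, the bound of Kowalski, Lin, Michel and Sawin \cite{KLMS}, which applies to more general twists of prime modulus, needs $N>q^{4/3+\eta}$.

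Theorem~\ref{thm1} follows quickly. The series $\sum\lambda(n)\chi(n)n^{-s}$ is $L(s,\pi\otimes\chi)$ without its Euler factors at $p|q$. By \eqref{lrs} below, the coefficients $a(m)$ of the product of these factors satisfy $\sum_m|a(m)|m^{-1/2}\ll q^\varepsilon$. The approximate functional equation \cite[Theorem 5.3]{IK} then gives
$$
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll(CT)^\varepsilon\Bigl(1+\sup_{V}\sup_{1\leq N\leq(CT^3)^{1/2+\varepsilon}}N^{-1/2}|S(N)|\Bigr),
$$
and $(CT^3)^{5/24}(CT)^{1/12}=C^{7/24}T^{17/24}$. The rest of the paper proves Theorem~\ref{thm2}.

Two ranges of $N$ can be removed at once. If $N<CT^{1+6\varepsilon}$, the trivial bound from Lemma~\ref{rs} suffices. If $N>C^{2/5}T^{8/5}$, the bound $S(N)\ll N^{1/2}(CT^3)^{1/4+\varepsilon}$ suffices, and this follows from convexity by Mellin inversion. So we assume that $T$ is large and
\begin{equation}\label{range}
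CT^{1+6\varepsilon}\leq N\leq C^{2/5}T^{8/5}.
\end{equation}
By complex conjugation we may also assume that $t\geq0$. Our parameters are
\begin{equation}\label{par}
R=\left(\frac N{CT}\right)^{1/6},\qquad P=N^{1/2},\qquad J=\frac{RT}{P}.
\end{equation}
From \eqref{range} one checks that
\begin{equation}\label{sizes}
C\leq T,\qquad R^2T\leq N\leq T^2,\qquad R\geq T^\varepsilon,\qquad R^3\leq J\leq T^{1/2}.
\end{equation}
Let $\mathcal R$ be the set of primes $r\in(R,2R]$ with $r\equiv1\bmod4$ and $r\nmid Mq$. Then $|\mathcal R|\gg R/\log T$. For $r\in\mathcal R$ let $\psi_r$ be the Legendre symbol modulo $r$, which is an even character. Write $e(z)=e^{2\pi iz}$. As usual the value of $\varepsilon$ may change from line to line, and a bar over an integer denotes its inverse to the relevant modulus.

In Section~\ref{recip} we reduce Theorem~\ref{thm2} to the following bound.

\begin{proposition}\label{prop}
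Let $1/2\leq K\ll T$ and $1\leq A\leq T$. Let $U$ be smooth, supported in $[1,2]$, with $U^{(j)}\ll_jT^{j\varepsilon}$. For complex numbers $\nu_r,\gamma_c,\alpha_j$ of modulus at most one, put
$$
\Sigma=\sum_{r\in\mathcal R}\nu_r\sum_{\substack{K<c\leq2K\\(c,Mqr)=1}}\gamma_c\psi_r(c)\sum_{\substack{j\leq A\\(j,c)=1}}\alpha_j\psi_r(j)\sum_n\lambda(n)\psi_r(n)\,e\left(-\frac{nj\,\overline{qr}}{c}\right)U\left(\frac nN\right).
$$
Then
$$
\Sigma\ll T^\varepsilon(AKNR)^{1/2}\left(K^2+\frac{CAK^3R^5}{N}\right)^{1/2}.
$$
\end{proposition}

Here is an informal account of the argument. We approximate $\chi(n)n^{-it}$ by additive characters to moduli $c\approx N^{1/2}$ and dualize the sum over $n$. This turns $S(N)/N$ into an average, over about $N$ Dirichlet characters $\xi$, of a root number times
$$
\sum_{j\approx T/N^{1/2}}\ \sum_{n\approx CN^{1/2}}\frac{\alpha_j\overline{\lambda(n)}}{(jn)^{1/2}}\;\xi(j)\bar\xi(n).
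$$
The large sieve bounds this average by $T^\varepsilon$, which only recovers the trivial estimate. There is room to spare, however, because there are only about $CT$ fractions $j/n$.

To use that room we need another variable inside $\xi$. The sum $S(N)$ hardly changes when $\pi$ and $\chi$ are both twisted by $\psi_r$, but the root numbers do change. The degree three side acquires the factor $\psi_r(c)^3\xi(r)^3$, and the degree one side acquires $\psi_r(c)^{-1}\xi(r)^{-1}$. Because $\psi_r$ is quadratic, the factors linking $r$ to $c$ cancel, and only $\xi(r^2)$ is left. We can therefore average over $r$ inside the large sieve. The twist multiplies the ranges of $j$ and $n$ by $R$ and $R^3$, so the fractions $r^2j/n$ have numerator times denominator of size $CTR^6=N$. Young's large sieve for rationals \cite{Y} is sharp up to this point, and it saves $R^{1/2}$. No bound for Kloosterman sums is needed. In degree four the same count would require $N>(CT)^2$, which is no better than convexity.

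The approximation in the first step is a version of the key identity of Holowinsky and Nelson \cite{HN} and Lin \cite{Lin}. Twisting both factors by the same character is an arithmetic counterpart of Munshi's insertion of $(n/m)^{iv}$ in \cite{Mu3}. What is added here is the choice of quadratic twists to varying moduli, which brings the problem within reach of Young's inequality.

\section{The functional equation and large sieve inequalities}

\subsection{Hecke eigenvalues}
For every unitary cuspidal representation of $GL(3)$, the inverse roots $\alpha_i(p)$ of the Euler factors and the archimedean parameters satisfy
\begin{equation}\label{lrs}
|\alpha_i(p)|\leq p^{2/5},\qquad\operatorname{Re}\mu_i\geq-\tfrac25 .
\end{equation}
See \cite{LRS}, and \cite{MS} for the ramified places. We also need the Rankin--Selberg bound uniformly in $\pi$, which is proved in \cite{Br} and \cite{Li}.

\begin{lemma}\label{rs}
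For $x\geq1$ we have $\sum_{n\leq x}|\lambda(n)|^2\ll_\varepsilon x(Cx)^\varepsilon$.
\end{lemma}

\begin{lemma}\label{hecke}
Let $(d,M)=1$. There are numbers $\beta_d(h)\ll d^{1/2}$, supported on $h|d^2$, such that for all $m\geq1$
$$
\lambda(dm)=\sum_{h|m}\beta_d(h)\lambda(m/h).
$$
\end{lemma}

\begin{proof}
Let $p^a\|d$ with $a\geq1$, and let $e_1,e_2,e_3$ be the elementary symmetric functions of the $\alpha_i(p)$. By unitarity $|e_3|=1$ and $|e_2|=|e_1|\leq3p^{2/5}$. With $\lambda(p^{-1})=0$, the recurrence for $\lambda(p^i)$ gives
\begin{multline*}
(1-e_1X+e_2X^2-e_3X^3)\sum_{i\geq0}\lambda(p^{a+i})X^i\\
=\lambda(p^a)+\bigl(e_3\lambda(p^{a-2})-e_2\lambda(p^{a-1})\bigr)X+e_3\lambda(p^{a-1})X^2 .
\end{multline*}
Each coefficient on the right is $O((a+1)^2p^{2a/5})$. Multiplying over $p|d$ proves the lemma.
\end{proof}

\subsection{Twisted sums}
For a character $\xi$ modulo $c$ let
$$
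G(n,\xi)=\sum_{u\bmod c}\xi(u)e\left(\frac{un}c\right),\qquad\tau(\xi)=G(1,\xi).
$$
By orthogonality, for $(a,c)=1$ and every integer $n$,
\begin{equation}\label{addmult}
e\left(\frac{an}c\right)=\frac1{\varphi(c)}\sum_{\xi\bmod c}\xi(a)G(n,\bar\xi).
\end{equation}
Suppose that $\xi$ is induced by the primitive character $\xi^\star$ modulo $k$, and that $c=\ell k$. Detecting the condition $(u,\ell)=1$ with the M\"obius function gives
\begin{equation}\label{gauss}
G(n,\bar\xi)=\tau(\overline{\xi^\star})\sum_{d|(n,\ell)}d\,\mu(\ell/d)\,\overline{\xi^\star}(\ell/d)\,\xi^\star(n/d).
\end{equation}

Now let $\xi$ be primitive modulo $k$, with $(k,M)=1$ and $\xi(-1)=\pm1$. Then $L(s,\pi\otimes\xi)=\sum\lambda(n)\xi(n)n^{-s}$ is entire. For $\operatorname{Re}s<0$ its functional equation reads
\begin{equation}\label{fe}
L(s,\pi\otimes\xi)=\omega(k)\xi(M)\tau(\xi)^3k^{-3s}\gamma_\pm(s)\sum_n\overline{\lambda(n)}\,\bar\xi(n)n^{s-1}.
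\end{equation}
Here $\omega$ comes from the central character of $\pi$. It is completely multiplicative and has modulus one on integers prime to $M$. The function $\gamma_\pm$ depends only on $\pi$ and the sign, and it includes the factor $M^{1/2-s}$. It is holomorphic for $\operatorname{Re}s\leq1/2$ and has modulus one on $\operatorname{Re}s=1/2$. For $\sigma=\operatorname{Re}s\leq1/2$, Stirling's formula gives $\gamma_\pm(s)\ll_\sigma(C(1+|s|)^3)^{1/2-\sigma}$.

\begin{lemma}\label{dual}
Let $\xi$ be as in \eqref{fe}, with $k\leq K_0\ll T^2$. Let $1/2\leq X\leq T^2$, let $U$ be as in Proposition~\ref{prop}, and put $B=T^{4\varepsilon}CK_0^3/X$. Then
\begin{multline*}
\sum_m\lambda(m)\xi(m)U\left(\frac mX\right)=X^{1/2}\,\frac{\omega(k)\xi(M)\tau(\xi)^3}{k^{3/2}}\\
\times\int_{\mathbb R}W(v)\gamma_\pm(\tfrac12+iv)k^{-3iv}\sum_{n\leq B}\frac{\overline{\lambda(n)}\,\bar\xi(n)}{n^{1/2-iv}}\,\mathrm dv+O(T^{-100}),
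\end{multline*}
where $W$ depends only on $U$ and $X$, and $\int|W(v)|\,\mathrm dv\ll T^{2\varepsilon}$.
\end{lemma}

\begin{proof}
The left side is $\frac1{2\pi i}\int_{(2)}\tilde U(s)X^sL(s,\pi\otimes\xi)\,\mathrm ds$. In vertical strips the Mellin transform satisfies $\tilde U(s)\ll_jT^{j\varepsilon}(1+|s|)^{-j}$. Move the contour to $\operatorname{Re}s=-D$, with $D$ a large integer, and apply \eqref{fe}. The terms $n>B$ contribute
$$
\ll_DT^{O(1)}\left(\frac{T^{3\varepsilon}CK_0^3}{XB}\right)^D=T^{O(1)-D\varepsilon}.
$$
For the terms $n\leq B$ move back to $\operatorname{Re}s=1/2$. This gives the formula with $W(v)=\tilde U(1/2+iv)X^{iv}/2\pi$.
\end{proof}

\subsection{Mean values}
The first of our three mean value estimates is the additive large sieve combined with Gallagher's lemma \cite[Theorem 1]{Ga}.

\begin{lemma}\label{gall}
Let $Y\geq1$, and let the points $x_i$ be $\delta$-spaced modulo one, with $\delta\leq1$. Then
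$$
\sum_i\int_{-Y}^Y\Bigl|\sum_{n\leq2N}a_ne(nx_i)n^{iv}\Bigr|^2\mathrm dv\ll\left(\frac Y\delta+N\right)\sum_n|a_n|^2 .
$$
\end{lemma}

\begin{lemma}\label{fourth}
Let $Y\geq2$, $J^2\leq kY$ and $|h_j|\leq j^{-1/2}$. Then
$$
\sum_{\eta\bmod k}\int_{-Y}^Y|L(\tfrac12+iv,\eta)|^2\Bigl|\sum_{j\leq2J}h_j\bar\eta(j)j^{iv}\Bigr|^2\mathrm dv\ll(kY)^{1+\varepsilon}.
$$
\end{lemma}

\begin{proof}
By Cauchy's inequality it suffices to bound the fourth moment of each factor by $(kY)^{1+\varepsilon}$. For the $L$-function this is \cite[Theorem 10.1]{Mo}, applied to each divisor of $k$. For the polynomial, apply the mean value theorem \cite[Theorem 6.4]{Mo} to its square, which has length at most $4kY$.
\end{proof}

The last estimate is Young's theorem \cite[Theorem 1.3]{Y}. A star restricts a sum to primitive characters, or to reduced residues.

\begin{lemma}\label{young}
For $K,X\geq1$ and any complex numbers $z(a,b)$,
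$$
\sum_{k\leq K}\ \sumstar_{\xi\bmod k}\Bigl|\sum_{\substack{ab\leq X\\(a,b)=1}}z(a,b)\xi(a)\bar\xi(b)\Bigr|^2\ll_\varepsilon(K^2+X)^{1+\varepsilon}\sum_{a,b}|z(a,b)|^2 .
$$
\end{lemma}

\section{Application of reciprocity}\label{recip}

In this section we deduce Theorem~\ref{thm2} from Proposition~\ref{prop}.

\subsection{An integral}
Put $y=2+t$, so that $T=qy$.

\begin{lemma}\label{weight}
There is a smooth function $w$, supported on positive $z\asymp y$ and satisfying $w^{(j)}\ll_jy^{-j}$, such that
$$
g(s)=\int_0^\infty w(z)e(-z)z^{-s-1}\,\mathrm dz
$$
obeys the bounds
$$
|g(1-it)|\gg y^{-3/2},\qquad g(\tfrac12+iv)\ll y^{-1}(1+|v|/y)^{-10}.
$$
\end{lemma}

\begin{proof}
Fix a smooth $w_0$ supported in $[1/2,2]$ with $w_0(1)=1$. For $t$ larger than a suitable constant $t_0$ take $w(z)=w_0(2\pi z/t)$. By stationary phase,
$$
|g(1-it)|=\frac{2\pi}t\left|\int w_0(x)x^{-2}e^{it(\log x-x)}\,\mathrm dx\right|\asymp t^{-3/2}.
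$$
For $t\leq t_0$ take a fixed non-negative bump supported so close to $1$ that the argument of $e(-z)z^{it}$ stays in $[-1,1]$. This gives the lower bound in both cases.

The phase in $g(1/2+iv)$ is $-2\pi z-v\log z$, and the amplitude has size $y^{-3/2}$. If $|v|/y$ is small, the first derivative test gives $O(y^{-3/2})$. If $|v|\asymp y$, the second derivative test gives $O(y^{-1})$. If $|v|/y$ is large, repeated integration by parts gives $O(y^{-1/2}|v|^{-11})$.
\end{proof}

\subsection{The identity}
Let $\mathcal J$ be the set of primes in $(J,2J]$ that do not divide $q$. By \eqref{sizes} it is disjoint from $\mathcal R$, and $|\mathcal J|\gg J/\log T$. For $r\in\mathcal R$ the character $\chi_r=\chi\psi_r$ is primitive modulo $qr$. Put
$$
S_r=\sum_n\lambda(n)\psi_r(n)\chi_r(n)n^{-it}V\left(\frac nN\right).
$$
This is $S(N)$ with the multiples of $r$ removed. An integer $n\leq2N$ has $O(\log T)$ prime factors, so Lemma~\ref{rs} gives
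\begin{equation}\label{avg}
S(N)=\frac1{|\mathcal R|}\sum_{r\in\mathcal R}S_r+O\left(\frac{NT^\varepsilon}R\right).
\end{equation}

We shall recover $S_r$ from the finite sum
\begin{multline}\label{Fr}
F_r=\sum_{(c,Mqr)=1}\chi_r(c)c^{-it}\sum_{j\in\mathcal J}\bar\chi_r(j)j^{it-1}\\
\times\sum_n\frac{\lambda(n)\psi_r(n)}nV\left(\frac nN\right)w\left(\frac{nj}{cqr}\right)e\left(-\frac{nj\,\overline{qr}}c\right).
\end{multline}
By reciprocity,
$$
e\left(-\frac{nj\,\overline{qr}}c\right)=e\left(\frac{nj\bar c}{qr}\right)e\left(-\frac{nj}{cqr}\right).
$$
Expand the first factor by \eqref{addmult}. For the second use the inversion formula $w(z)e(-z)=\frac1{2\pi i}\int_{(2)}g(s)z^s\,\mathrm ds$. The result is
\begin{equation}\label{mellin}
F_r=\frac1{\varphi(qr)}\sum_{\xi\bmod qr}\frac1{2\pi i}\int_{(2)}\frac{g(s)}{(qr)^s}L_M(s+it,\chi_r\bar\xi)H(s+it,\chi_r\bar\xi)D_r(s,\xi)\,\mathrm ds,
\end{equation}
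where
$$
L_M(s,\eta)=\sum_{(c,M)=1}\frac{\eta(c)}{c^s},\qquad H(s,\eta)=\sum_{j\in\mathcal J}\bar\eta(j)j^{s-1}
$$
and
$$
D_r(s,\xi)=\sum_n\lambda(n)\psi_r(n)G(n,\bar\xi)n^{s-1}V\left(\frac nN\right).
$$

Move the contour to $\operatorname{Re}s=1/2$. The only pole occurs for $\xi=\chi_r$, at $s=1-it$. Since $\chi_r$ is primitive, $D_r(1-it,\chi_r)=\tau(\bar\chi_r)S_r$. Hence
\begin{equation}\label{key}
F_r=\kappa_rS_r+E_r,
\end{equation}
where $E_r$ is the right side of \eqref{mellin} on the new line, and
$$
\kappa_r=\frac{g(1-it)}{(qr)^{1-it}}\,\frac{\tau(\bar\chi_r)}{\varphi(qr)}\,\frac{\varphi(Mqr)}{Mqr}\,|\mathcal J|.
$$
By Lemma~\ref{weight},
\begin{equation}\label{kappa}
|\kappa_r|^{-1}\ll T^\varepsilon\,\frac{(TR)^{3/2}}J.
\end{equation}

\subsection{Bounding $E_r$}
Here it is important to keep the sum over $r$.

\begin{lemma}\label{error}
We have $\sum_{r\in\mathcal R}|E_r|\ll T^\varepsilon(N/T)^{1/2}$.
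\end{lemma}

\begin{proof}
Write $s=1/2+iv$, and for $Y\geq y$ let
$$
I(Y)=\sum_{r\in\mathcal R}\frac1{\varphi(qr)}\sum_{\xi\bmod qr}\int_{-Y}^Y|L_MHD_r|\,\mathrm dv,
$$
with the same arguments as in \eqref{mellin}. We claim that
\begin{equation}\label{IY}
I(Y)\ll T^\varepsilon(Y/y)^2(RyN)^{1/2}.
\end{equation}
Granting this, Lemma~\ref{weight} and a dyadic subdivision give
$$
\sum_r|E_r|\ll T^\varepsilon(qR)^{-1/2}y^{-1}(RyN)^{1/2}=T^\varepsilon(N/T)^{1/2}.
$$

To prove the claim, factor $\xi=\xi_1\theta$ with $\xi_1$ modulo $q$ and $\theta$ modulo $r$. Then $G(n,\bar\xi)=\bar\xi_1(r)\bar\theta(q)G(n,\bar\xi_1)G(n,\bar\theta)$, and $G(n,\bar\theta)=\theta(n)\tau(\bar\theta)$ for $r\nmid n$. Put $a_n=\lambda(n)n^{-1/2}V(n/N)$, so that $\sum|a_n|^2\ll T^\varepsilon$. Using $|\tau(\bar\theta)|^2\leq r$ and orthogonality in $\xi_1$, we get
\begin{equation}\label{Dsq}
\frac1{\varphi(qr)}\sum_{\xi_1}|D_r(s,\xi_1\theta)|^2\leq\frac r{\varphi(r)}\ \sumstar_{u\bmod q}\Bigl|\sum_na_n(\psi_r\theta)(n)e\left(\frac{un}q\right)n^{iv}\Bigr|^2 .
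\end{equation}

\emph{The terms with $\theta\neq\psi_r$.} Here $\psi_r\theta$ runs over the primitive characters modulo $r$. Express them by Gauss sums and then extend the sum to all characters modulo $r$. The sum of \eqref{Dsq} over these $\theta$ is at most
$$
\sumstar_{u\bmod q}\ \sumstar_{b\bmod r}\Bigl|\sum_na_ne\left(\frac{un}q+\frac{bn}r\right)n^{iv}\Bigr|^2 .
$$
As $r,u,b$ vary, the points $u/q+b/r$ are $(4qR^2)^{-1}$-spaced modulo one. By Lemma~\ref{gall} and \eqref{sizes},
$$
\sum_r\frac1{\varphi(qr)}\sum_{\xi:\ \theta\neq\psi_r}\int_{-Y}^Y|D_r|^2\,\mathrm dv\ll T^\varepsilon(qR^2Y+N)\ll T^\varepsilon N\,\frac Yy .
$$
The Euler factors at $p|M$ cost only $T^\varepsilon$, and $|v+t|\leq2Y$. So Lemma~\ref{fourth} with $k=qr$ bounds the corresponding mean square of $|L_MH|$ by $(TY)^\varepsilon RY$. By Cauchy's inequality these terms satisfy \eqref{IY}.

\emph{The terms with $\theta=\psi_r$.} Apply Lemma~\ref{gall} to \eqref{Dsq} for each $r$ separately, with $\delta=1/q$. The mean square of $|D_r|$ is now $O(T^\varepsilon RNY/y)$, which is larger by a factor $R$. On the other hand $\chi_r\bar\xi$ is induced by the character $\chi\bar\xi_1$ modulo $q$. Since $J^2\leq T\leq qY$, we may apply Lemma~\ref{fourth} with $k=q$. The mean square of $|L_MH|$ is then
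$$
\ll\sum_r\frac{(TY)^\varepsilon qY}{\varphi(qr)}\ll(TY)^\varepsilon Y,
$$
which is smaller by a factor $R$. So these terms also satisfy \eqref{IY}.
\end{proof}

By \eqref{par}, \eqref{kappa} and Lemma~\ref{error},
$$
\frac1{|\mathcal R|}\sum_r\left|\frac{E_r}{\kappa_r}\right|\ll T^\varepsilon\frac{T(RN)^{1/2}}J=T^\varepsilon\frac N{R^{1/2}}.
$$
Together with \eqref{avg} and \eqref{key}, this gives
\begin{equation}\label{SF}
S(N)=\frac1{|\mathcal R|}\sum_{r\in\mathcal R}\frac{F_r}{\kappa_r}+O\left(T^\varepsilon\frac N{R^{1/2}}\right).
\end{equation}

\subsection{Bounding $S(N)$}
The support of $w$ confines $c$ in \eqref{Fr} to $c\asymp NJ/(TR)=P$. We impose this restriction explicitly, as a union of $O(1)$ dyadic intervals that do not depend on the other variables. Next we write
$$
w(z)=\int_{\mathbb R}\hat w(u)(z/y)^{iu}\,\mathrm du,\qquad\hat w(u)\ll_D(1+|u|)^{-D},
$$
and discard the range $|u|>T^\varepsilon$ at a negligible cost. For fixed $u$ the factor $(nj/(cqry))^{iu}$ separates. Put $U(x)=x^{iu-1}V(x)$. By \eqref{kappa},
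\begin{equation}\label{FSigma}
\frac1{|\mathcal R|}\sum_r\frac{F_r}{\kappa_r}\ll T^\varepsilon\frac{(TR)^{3/2}}{J^2NR}\,\sup|\Sigma'|+1.
\end{equation}
Here $\Sigma'$ is a sum of the shape $\Sigma$ with $K\asymp P$ and $\alpha_j$ supported on $\mathcal J$, except that the condition $(j,c)=1$ is absent.

For the terms with $(j,c)=1$ use Proposition~\ref{prop} with $A=2J$. Since $CJPR^5=CTR^6=N$, they contribute
\begin{equation}\label{Sigmabd}
\ll T^\varepsilon(JP^3NR)^{1/2}.
\end{equation}
In the remaining terms $c=jc'$, because $j$ is prime. Then $\psi_r(c)\psi_r(j)=\psi_r(c')$, and the exponential becomes $e(-n\,\overline{qr}/c')$. For each $j$ this is a sum of the shape $\Sigma$ with $K\asymp P/J$ and $A=1$. By Proposition~\ref{prop} it is $O(T^\varepsilon(P/J)^{3/2}(NR)^{1/2})$, and the sum over $j$ is smaller than \eqref{Sigmabd}.

Insert \eqref{Sigmabd} in \eqref{FSigma} and use $TR/J=P$. With \eqref{SF} we obtain
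$$
S(N)\ll T^\varepsilon\frac{P^3}{(NR)^{1/2}}+T^\varepsilon\frac N{R^{1/2}}\ll T^\varepsilon N^{11/12}(CT)^{1/12}.
$$
Thus Theorem~\ref{thm2} follows from Proposition~\ref{prop}, which we now prove.

\section{Application of the functional equation}

\subsection{Passing to primitive characters}
Apply \eqref{addmult} to the exponential in $\Sigma$, with $a=-j\,\overline{qr}$. Each character modulo $c$ is induced by a unique primitive character $\xi$, of modulus $k$ say, where $c=\ell k$. By \eqref{gauss} and Lemma~\ref{hecke},
\begin{multline}\label{prim}
\Sigma=\sum_{\substack{K<\ell k\leq2K\\(\ell k,Mq)=1}}\frac{\gamma_{\ell k}}{\varphi(\ell k)}\sum_{d|\ell}\sum_{h|d^2}d\,\mu(\ell/d)\beta_d(h)\\
\times\sumstar_{\xi\bmod k}\tau(\bar\xi)\,\xi(-h)\,\bar\xi(q\ell/d)\,Z(\xi),
\end{multline}
where
\begin{multline*}
Z(\xi)=\sum_{\substack{r\in\mathcal R\\r\nmid\ell}}\nu_r\psi_r(\ell dh)\,\psi_r(k)\bar\xi(r)\sum_{\substack{j\leq A\\(j,\ell)=1}}\alpha_j\psi_r(j)\xi(j)\\
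\times\sum_m\lambda(m)(\psi_r\xi)(m)U\left(\frac{dhm}N\right).
\end{multline*}
The conditions $(jr,k)=1$ are enforced by the factors $\xi(j)$ and $\bar\xi(r)$. We may assume that $X=N/(dh)$ is at least $1/2$, as otherwise the sum over $m$ is empty.

\subsection{The root number}
For $r\nmid k$ the character $\psi_r\xi$ is primitive modulo $kr$. Its parity is that of $\xi$, and so does not depend on $r$. We apply Lemma~\ref{dual} to the sum over $m$ with $K_0=4KR/\ell$. The dual length $B$ is independent of $k$ and $r$. Since $d\leq\ell$, it satisfies
\begin{equation}\label{B}
B\ll T^\varepsilon\frac{CK^3R^3dh}{\ell^3N}\ll T^\varepsilon\frac h{\ell^2}\cdot\frac{CK^3R^3}N .
\end{equation}

Since $r\equiv1\bmod4$, we have $\tau(\psi_r\xi)=r^{1/2}\psi_r(k)\xi(r)\tau(\xi)$. Hence
\begin{equation}\label{root}
\psi_r(k)\bar\xi(r)\,\frac{\tau(\psi_r\xi)^3}{(kr)^{3/2}}=\psi_r(k)^4\,\xi(r)^2\,\frac{\tau(\xi)^3}{k^{3/2}}=\xi(r^2)\,\frac{\tau(\xi)^3}{k^{3/2}}.
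\end{equation}
The other factors supplied by Lemma~\ref{dual} are $\omega(kr)$, $(\psi_r\xi)(M)$, $(kr)^{-3iv}$ and $\gamma_\pm(1/2+iv)$. Each is a product of a function of $r$ and a function of $\xi$, both of modulus one. For fixed $\ell,d,h,v$ we absorb the functions of $r$ into $\nu_r$. We remove the functions of $\xi$ by taking absolute values.

In \eqref{prim} we have $\varphi(\ell k)\gg KT^{-\varepsilon}$, $|\tau(\bar\xi)|\ll(K/\ell)^{1/2}$ and
$$
d\,|\beta_d(h)|X^{1/2}\ll d\,(N/h)^{1/2}\leq\ell\,(N/h)^{1/2}.
$$
The error terms from Lemma~\ref{dual} add up to $O(1)$. We have proved the following.

\begin{lemma}\label{reduce}
We have
$$
\Sigma\ll T^\varepsilon\sum_{\ell\leq2K}\sum_{d|\ell}\sum_{h|d^2}\left(\frac{\ell N}{hK}\right)^{1/2}\sup\Omega+1,
$$
where
$$
\Omega=\sum_{k\leq2K/\ell}\ \sumstar_{\xi\bmod k}\Bigl|\sum_{r\in\mathcal R}\sum_{j\leq A}\sum_{n\leq B}\nu'_r\alpha'_jb_n\,\psi_r(jn)\,\xi(r^2j)\bar\xi(n)\Bigr|
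$$
and $B$ satisfies \eqref{B}. The supremum is over coefficients, independent of $k$ and $\xi$, with $|\nu'_r|\leq1$, $|\alpha'_j|\leq1$ and $|b_n|\leq|\lambda(n)|n^{-1/2}$.
\end{lemma}

\section{Application of Cauchy's inequality and the large sieve}

\subsection{Bounding $\Omega$}
Lemma~\ref{young} requires fractions in lowest terms. The factor $\psi_r(jn)$ forces $r\nmid jn$, so $(r^2j,n)=(j,n)$. We sort the terms by $f=(j,n)$ and write $j=fj_1$, $n=fn_1$. Since $|\xi(f)|\leq1$,
$$
\Omega\leq\sum_{f\leq A}\ \sum_{k\leq2K/\ell}\ \sumstar_{\xi\bmod k}\Bigl|\sum_{(a,n_1)=1}z_f(a,n_1)\xi(a)\bar\xi(n_1)\Bigr|,
$$
where
$$
z_f(a,n_1)=b_{fn_1}\sum_{\substack{r^2j_1=a\\r\in\mathcal R,\ j_1\leq A/f}}\nu'_r\,\alpha'_{fj_1}\psi_r(f^2j_1n_1)
$$
and $b_n=0$ for $n>B$. These coefficients are supported on $an_1\leq4R^2AB$. The sum defining them has $O(T^\varepsilon)$ terms, so
$$
\sum_{a,n_1}|z_f(a,n_1)|^2\ll T^\varepsilon\frac{RA}f\sum_{f|n}|b_n|^2 .
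$$
There are $O(K^2/\ell^2)$ characters $\xi$. By Cauchy's inequality and Lemma~\ref{young},
$$
\Omega\ll T^\varepsilon\frac K\ell\left(\frac{K^2}{\ell^2}+R^2AB\right)^{1/2}(RA)^{1/2}\sum_{f\leq A}\Bigl(\frac1f\sum_{f|n}|b_n|^2\Bigr)^{1/2}.
$$
The sum over $f$ is $O(T^\varepsilon)$, by Cauchy's inequality, the divisor bound and Lemma~\ref{rs}. Inserting \eqref{B}, we get
$$
\Omega\ll T^\varepsilon\frac{h^{1/2}K(RA)^{1/2}}{\ell^2}\left(K^2+\frac{CAK^3R^5}N\right)^{1/2}.
$$

\subsection{Bounding $\Sigma$}
We substitute this in Lemma~\ref{reduce}. The powers of $h$ cancel, and for each $\ell$ there are $O(T^\varepsilon)$ pairs $(d,h)$. Therefore
$$
\Sigma\ll T^\varepsilon(AKNR)^{1/2}\left(K^2+\frac{CAK^3R^5}N\right)^{1/2}\sum_{\ell\geq1}\ell^{-3/2}.
$$
The last series converges. This proves Proposition~\ref{prop}, and with it Theorems~\ref{thm1} and~\ref{thm2}.

\end{document}
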